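\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bv}[1]{[\![#1]\!]}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\numberwithin{equation}{section}

\begin{document}

\title[Global BV solutions for radiative systems]{Global BV solutions and the singular limit\\ for radiative hyperbolic--elliptic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Cauchy problem for the system of a radiating gas
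\[
u_t+f(u)_x+Lq_x=0,\qquad -\e^2q_{xx}+Rq+\e\,g(u)_x=0,
\]
where $u\in\R^n$, $q\in\R$, the flux $f$ is strictly hyperbolic and $(\ell_i\cdot L)(\nabla g\cdot r_i)>0$ for every characteristic field. It is proved that every initial datum of small total variation, possibly discontinuous, generates a unique global admissible solution. The total variation and the $L^1$ Lipschitz constant of the flow are bounded uniformly in time and in $\e$. The total strength of the shocks contained in the solution decays like $e^{-ct/\e}$. As $\e\to0$, the solutions converge to the vanishing viscosity solution of $u_t+f(u)_x=0$. Neither genuine nonlinearity nor a convex entropy is assumed, and the radiative Euler equations are included.
\end{abstract}

\maketitle

\section{Introduction}

A hot inviscid gas that exchanges energy by radiation is described, in the differential approximation \cite{Ham}, by a system of the form
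\begin{equation}\label{sys}
\begin{cases}
u_t+f(u)_x+Lq_x=0,\\
-\e^2q_{xx}+Rq+\e\,g(u)_x=0,
\end{cases}
\qquad x\in\R,\quad t>0.
\end{equation}
Here $u\in\R^n$, the scalar $q$ is the radiative heat flux, $R>0$ and $L\in\R^n$ are constant, and $\e>0$ measures the mean free path of the photons. The functions $f$ and $g$ are smooth near a state $u_*$. For $\e=0$ one finds the reduced system
\begin{equation}\label{red}
u_t+f(u)_x=0.
\end{equation}
We assume throughout that $A(u):=\nabla f(u)$ has distinct real eigenvalues $\lambda_i(u)$, with dual bases of eigenvectors $\ell_i(u)$, $r_i(u)$, and that
\begin{equation}\label{hyp}
b_i:=(\ell_i(u_*)\cdot L)\,(\nabla g(u_*)\cdot r_i(u_*))>0,\qquad i=1,\dots,n.
\end{equation}
This is the condition under which Lattanzio, Mascia and Serre \cite{LMS} constructed radiative shock profiles of the $i$-th family. It holds at every state of an ideal gas. Indeed, with density $\varrho$, temperature $\vartheta$, $L=(0,0,1)$ and $g=\vartheta^4$, the Euler equations give
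\[
(b_1,b_2,b_3)=\frac{2\vartheta^3}{\gamma\varrho c_v}\,(\gamma-1,\,2,\,\gamma-1).
\]

In the \emph{scalar case} the flow of \eqref{sys} is an $L^1$ contraction. This yields global existence, uniqueness, and convergence to the entropy solution of \eqref{red} \cite{ST,LM}. The flow is not smoothing: jumps propagate, and steep data break in finite time \cite{KN99}. The natural setting is therefore a class of discontinuous functions.

For \emph{systems} no contraction principle is available, and the global theory concerns smooth solutions close to special ones. These are constants \cite{KNN}, shock profiles \cite{NPZ} and, for the Euler equations, composite Riemann patterns \cite{CE}. The singular limit for smooth solutions is studied in \cite{KN01}. For data of small total variation and genuinely nonlinear or linearly degenerate fields, Colombo and Guerra \cite{CG} proved well-posedness locally in time. Their global theory \cite{CG2} requires a diagonally dominant source, which the rank--one matrix $L\otimes\nabla g$ cannot provide when $n\ge2$.

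Let us fix the class of solutions. We write $\bv{u}:=\|u-u_*\|_\infty+\TV(u)$.

\begin{definition}
A small jump $(u_-,u_+;s)$ satisfying the Rankine--Hugoniot condition for \eqref{red} is an {\sc admissible shock} if it satisfies Liu's condition: $s$ does not exceed the speed of the jump from $u_-$ to any state lying between $u_-$ and $u_+$ on the same Hugoniot curve.
\end{definition}

\begin{definition}
An {\sc admissible solution} of \eqref{sys}, or of \eqref{red}, is a weak solution $u\in C([0,\infty);L^1_{loc})$, with $\bv{u(t)}$ and $q$ bounded, such that for almost every $t$ all jumps of $u(t,\cdot)$ are admissible shocks.
\end{definition}

The existence of a shock profile says that one particular solution of \eqref{red} is a limit of solutions of \eqref{sys}. The general question behind it is the following.

\begin{quote}
{\sc Problem.} {\sl Does every datum of small total variation generate a global admissible solution of \eqref{sys}, with bounds independent of $\e$? Does it converge to the admissible solution of \eqref{red}?}
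\end{quote}

For artificial viscosity the answer is due to Bianchini and Bressan. We shall use it in the following form.

\begin{theorem}[\cite{BB,Bi03,BDL}]\label{thBB}
Let $\bv{\bar u}$ be small. As $\nu\to0$, the solutions of $u_t+f(u)_x=\nu u_{xx}$, with datum $\bar u$ or a mollification tending to it, converge in $L^1_{loc}$ to an admissible solution $S_t\bar u$ of \eqref{red}. For Riemann data this solution is self-similar, and it consists of the single jump $(u_-,u_+;s)$ if and only if that jump is an admissible shock.
\end{theorem}

Uniform BV bounds are also known for the Jin--Xin relaxation \cite{Bi06} and for nonsingular viscosity matrices commuting with $A$ \cite{HJ}. For the barotropic Navier--Stokes equations, convergence has been obtained by relative entropy, without BV bounds \cite{CKV}. The dissipation in \eqref{sys} has rank one, does not commute with $A$, and lets shocks survive. Our results are the following; all constants are independent of $\e$.

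\begin{theorem}\label{th1}
Assume \eqref{hyp}. There exist $\delta_1>\delta_0>0$ and $C>0$ such that, for every $\e>0$ and every $\bar u$ with $\bv{\bar u}\le\delta_0$, system \eqref{sys} has exactly one global admissible solution $u(t)=S^\e_t\bar u$ with $u(0)=\bar u$ and $\sup_t\bv{u(t)}\le\delta_1$. For any two such data and all $t,\tau\ge0$,
\begin{equation}\label{main}
\TV(S^\e_t\bar u)\le C\,\TV(\bar u),\qquad
\|S^\e_t\bar u-S^\e_\tau\bar w\|_{L^1}\le C\bigl(\|\bar u-\bar w\|_{L^1}+|t-\tau|\bigr).
\end{equation}
\end{theorem}

\begin{theorem}\label{th2}
There is $c>0$ such that $S^\e_t\bar u=\tilde u(t)+z(t)$, where
\[
\e\|\tilde u_x\|_\infty+\e^2\|\tilde u_{xx}\|_\infty\le C\,\TV(\bar u),\qquad
\e^{-1}\|z\|_{L^1}+\TV(z)\le Ce^{-ct/\e}\,\TV(\bar u).
\]
In particular, the sum of the jumps of $S^\e_t\bar u$ is at most $Ce^{-ct/\e}\,\TV(\bar u)$.
\end{theorem}

\begin{theorem}\label{th3}
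If $\bv{\bar u^\e}\le\delta_0$ and $\bar u^\e\to\bar u$ in $L^1_{loc}$ as $\e\to0$, then $S^\e_t\bar u^\e\to S_t\bar u$ in $L^1_{loc}$, uniformly on bounded time intervals.
\end{theorem}

\begin{remark}
Fix $\e$. By \eqref{main}, all weak radiative shocks are $L^1$ stable, with a constant independent of their amplitude, also for nonconvex fluxes. By scaling, Theorem \ref{th3} shows that $u(t,t\,\cdot)$ tends in $L^1_{loc}$, as $t\to\infty$, to the Riemann solution with data $\bar u(\pm\infty)$. Large radiative shocks, which contain a permanent jump, are not covered by our results.
\end{remark}

The proof has two parts. The first is an $L^1$ estimate for the linearization $h_t+(Xh)_x=0$ about a smooth solution. The derivative of a travelling wave is an eigenfunction of $X$, with the speed as eigenvalue. We write $h$ as a sum of components of Hilbert--valued approximate eigenfunctions, whose ``speed'' is a shift operator. These obey scalar first order equations, for which length and area functionals decrease. The second part removes the smoothness. We show that high frequencies are damped even across shocks, and deduce that a BV solution is tracked exponentially fast by a smooth approximate solution.

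Several ingredients are borrowed. Length and area functionals, and the homotopy argument, come from \cite{BB}; the transversal functional goes back to \cite{Gl}. The matrix $\Theta$ below is a compensating matrix \cite{SK}, used in the spirit of Dafermos' redistribution of damping \cite{Daf}. The feedback terms resemble those of data assimilation \cite{AOT}. The uniqueness argument adapts \cite{BDL}, and the reduction of the profile equation is that of \cite{LMS}.

Section \ref{s2} contains the damping estimates. The linearized flow is reduced to scalar equations in Section \ref{s3} and estimated in Section \ref{s4}. Solutions are constructed in Section \ref{s5}. Uniqueness and the singular limit are treated in Section \ref{s6}.

\section{Damping of the high frequencies}\label{s2}

Rescaling $(t,x)$ by $\e/\sqrt R$, and changing $q$, $L$ and the coordinates of $u$, we may assume
\[
\e=R=1,\quad u_*=0,\quad A_0:=A(0)=\mathrm{diag}(\lambda_i),\quad L=\nabla g(0)=\beta,\quad\beta_i=\sqrt{b_i}.
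\]
Set $B=\beta\beta^T$, $D=\mathrm{diag}(b_i)$ and $K(x)=\frac12e^{-|x|}$, so that $K''*h=K*h-h$. Then $q=-K'*g(u)$, and \eqref{sys} becomes
\begin{equation}\label{eq}
u_t+f(u)_x=\mathcal G(u):=\beta\,\bigl(K*g(u)-g(u)\bigr).
\end{equation}
We write $\|\cdot\|_p$ for the norm of $L^p(\R)$. The small parameter $\delta$ is always chosen last. Constants, including those implied by $\lesssim$, never depend on $\delta$, on the final time $T$ or on the viscosity $\nu$.

Let $p\in\{1,\infty\}$ and $\nu\ge0$. For $0\le t\le T$ we consider
\begin{equation}\label{lin}
h_t+(Ah)_x-\nu h_{xx}+B(h-K*h)=F,
\end{equation}
where $h$ takes values in $\R^n$, or in $\R^n\otimes E$ with $E$ a Hilbert space. We assume that the smooth matrix $A(t,x)$ satisfies
\[
\|A-A_0\|_\infty+\min\{\|A_x\|_p,\|A_x\|_\infty\}\lesssim\delta
\]
for all $t$, and that for $\tau\le t$
\begin{equation}\label{damp}
w_t+(Aw)_x-\nu w_{xx}+Dw=0\quad\Longrightarrow\quad\|w(t)\|_p\le C_0e^{-c_0(t-\tau)}\|w(\tau)\|_p.
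\end{equation}
Condition \eqref{damp} holds if $\nu=0$ and $|A_t|+|A_x|\lesssim\delta$. In that case the components of $w$ in the eigenbasis of $A$ satisfy $\dot w_i+b_iw_i=O(\delta)|w|$ along characteristics.

\begin{lemma}\label{lemD}
Let $\delta$ be small.

{\rm(a)} For $0\le c\le c_0/2$ and $|h|_c:=\sup_te^{ct}\|h(t)\|_p$, solutions of \eqref{lin} satisfy
\[
|h|_c\lesssim\|h(0)\|_p+|F|_c+|K*K*h|_c .
\]

{\rm(b)} Let $p=1$, let $M$ be a constant bounded operator, and fix $\gamma\in(0,1]$ with $\gamma\|M\|^2$ small. If $\gamma(K*h-MK'*K*h)$ is added to the left side of \eqref{lin}, then for some $c>0$
\[
\|h(t)\|_1\lesssim e^{-ct}\|h(0)\|_1+\int_0^te^{-c(t-\tau)}\|F(\tau)\|_1\,d\tau .
\]
\end{lemma}

\begin{proof}
(a) Let $\Theta_{jk}=B_{jk}/(\lambda_k-\lambda_j)$ for $j\ne k$, and $\Theta_{jj}=0$. This matrix is skew, and $B+A_0\Theta-\Theta A_0=D$. Write $\simeq$ for equality up to terms of norm $\lesssim\|F\|_p+\delta\|h\|_p+\|K*h\|_p+\|K'*h\|_p$. Then
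\[
(\partial_t-\nu\partial_x^2)K'*h\simeq A_0h,\qquad (A\Theta K'*h)_x\simeq-A_0\Theta h .
\]
Hence $w=h+\Theta K'*h$ satisfies $w_t+(Aw)_x-\nu w_{xx}+Dw\simeq0$. We apply \eqref{damp}, and conclude by the inequality
\begin{equation}\label{interp}
\|K*h\|_p+\|K'*h\|_p\le\theta\|h\|_p+C_\theta\|K*K*h\|_p,\qquad\theta>0.
\end{equation}
To prove \eqref{interp}, approximate $K$ and $K'$ in $L^1$ by test functions $\zeta$, and use $\zeta=\bigl((1-\partial_x^2)^2\zeta\bigr)*K*K$.

(b) By Duhamel's formula we may take $F=0$. Put $\hat K=(1+\xi^2)^{-1}$, $\kappa=\xi\hat K$ and $m=1-\hat K\ge\kappa^2$. For $A=A_0$ and $\nu=0$ the symbol of the equation is
\[
\mathcal M(\xi)=i\xi A_0+mB+\gamma\hat K(I-i\kappa M).
\]
Let $\mathcal E=|a|^2+\theta\langle i\kappa\Theta a,a\rangle$. Along $a'=-(i\xi A_0+mB)a$,
\[
\mathcal E'\le-2m\langle Ba,a\rangle+\theta m\langle(B-D)a,a\rangle+C\theta m|Ba||a|\le-cm\,\mathcal E
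\]
for $\theta$ small. The remaining part of $\mathcal M$ contributes at most $(-\gamma\hat K+C\gamma\|M\|^2\kappa^2)\mathcal E$. Therefore $\|e^{-t\mathcal M}\|\lesssim e^{-c\gamma t}$.

The first two derivatives of $\mathcal M$ are bounded. So the multiplier $e^{-t\mathcal M}\hat K$ has a kernel bounded by $C(1+t)^2e^{-c\gamma t}(1+x^2)^{-1}$. Viscosity only adds a convolution with the heat kernel. Now $K*K*h$ solves the constant coefficient equation with source $-K*K'*((A-A_0)h)$. Thus, for $c$ small,
\[
|K*K*h|_c\lesssim\|h(0)\|_1+\delta|h|_c .
\]
Together with (a) and \eqref{interp}, this gives $|h|_c\lesssim\|h(0)\|_1$.
\end{proof}

\section{Reduction of the linearized system to scalar equations}\label{s3}

In this section and the next we treat two fluxes at the same time:
\[
\text{(R)}\quad\cF(u)=f(u)-\beta K'*g(u),\qquad\qquad\text{(V)}\quad\cF(u)=f(u)-u_x .
\]
The second one will serve to resolve the shocks. The derivative $X=X_u$ of $\cF$ is given, respectively, by
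\[
Xh=A(u)h-\beta K'*(\nabla g(u)\cdot h),\qquad Xh=A(u)h-h_x .
\]
We denote by $X_0$ its value at $u=0$, and set $\cL h=h_t+(Xh)_x$.

Let $u$ be a smooth solution of $u_t+\cF(u)_x=\varphi$ on $[0,T]$, with $\varphi(t)\in W^{1,1}$ and
\begin{equation}\label{back}
\sup_t\bigl(\|u\|_{W^{2,\infty}}+\|\varphi\|_\infty\bigr)+\|u_x(0)\|_1+\int_0^T\|\varphi_x\|_1\,dt\le\delta .
\end{equation}
Characteristics in case (R), and the heat kernel in case (V), give the short time bound
\begin{equation}\label{short}
\|h(t)\|_1+\int_\tau^t\|Xh\|_1\lesssim\|h(\tau)\|_1+\int_\tau^t\|\cL h\|_1,\qquad 0\le t-\tau\le2 .
\end{equation}
We set $u(t)=u(0)$ for $t<0$ and $\Omega=(-\infty,T]\times\R$, and write $\|\cdot\|_\Omega$ for the norm of $L^1(\Omega)$. Fix a family $i$. Put $\lambda=\lambda_i$, and $\mu=b_i$ in case (R), $\mu=1$ in case (V).

\begin{proposition}\label{propR}
There exist $\rho_0>0$ and, for $\delta$ small, measurable functions $\Lambda_k:\Omega\to\R$ and $\mathsf r_k:\Omega\to\R^n$, depending only on $u$ and $i$, with
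\[
|\Lambda_k|+|\mathsf r_k|\lesssim(2\rho_0)^{-k}\quad(k\ge0),\qquad|\Lambda_0|+|\Lambda_1+\mu^{-1}|\lesssim\delta,
\]
and with the following property. Let $N$ be an operator on a real Hilbert space $E$, with $\|N\|\le\rho_0$. Let $H\in L^1(\Omega;\R^n\otimes E)$ vanish for $t<0$, and assume that $F=\cL H$ and $e=(X-\lambda-N)H$ are integrable. Then there is a smooth $P:\Omega\to E$, vanishing for $t\le0$, such that $\|P(t)\|_\infty\lesssim\int_{t-1}^t\|H\|_1$ and
\begin{equation}\label{scalar}
P_t+(\lambda+N)P_x=\psi_0,\qquad P_x=\Lambda(N)P+\psi_1,\qquad H=\mathsf r(N)P+\psi_2 .
\end{equation}
Here $\Lambda(N)=\sum\Lambda_kN^k$, $\mathsf r(N)=\sum\mathsf r_kN^k$, and $\|\psi_j\|_\Omega\lesssim\|F\|_\Omega+\|e\|_\Omega$.
\end{proposition}

\begin{proof}
Fix a small $a>0$. For $z_0\in\Omega$, let $\mathcal Z(z_0)$ be the space of Borel functions on $\Omega$ with norm $\sup_ze^{-a|z-z_0|}|w(z)|$. Call an operator \emph{tame} if it is bounded on $L^1(\Omega)$ and on $\mathcal Z(z_0)$, uniformly in $z_0$ and $T$. We use only three kinds of tame operators, and their sums and products:
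\begin{itemize}
\item multiplications by bounded functions;
\item convolutions with exponentially decaying measures supported in $\{t\ge0\}$;
\item in case (R), the operator $\mathcal T=(\partial_t+\lambda_i(u)\partial_x+b_i)^{-1}$, given by integration along backward characteristics.
\end{itemize}
They act on $E$--valued functions and commute with $N$. The symbol $\cO(w_1,w_2,\dots)$ stands for $\sum T_jw_j$, with tame $T_j$ independent of $E$, $N$ and $H$.

\emph{Step 1.} Let $y=(X_0-\lambda)H$. Let $P^0=K*(\mathbf m\cdot H)$, where $\mathbf m=\beta/\beta_i$ in case (R) and $\mathbf m$ is the basis vector $\mathbf e_i$ in case (V). We claim that
\begin{equation}\label{st1}
P^0_x=-\mu^{-1}T'y_i,\qquad H=(T''P^0)\,\mathbf e_i+\cO(y,F,\delta H),
\end{equation}
with tame scalar operators such that $T'1=T''1=1$.

In case (V), $y_j=(\lambda_j-\lambda-\partial_x)H_j$. Hence $H_j=\cO(y)$ for $j\ne i$, while $P^0_x=-K*y_i$ and $H_i=P^0+K'*y_i$.

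In case (R), $y_j=(\lambda_j-\lambda)H_j-\beta_j\beta_iP^0_x$. Hence $P^0_x=-y_i/b_i$, and again $H_j=\cO(y)$ for $j\ne i$. Multiplying $\cL H=F$ by $\ell_i(u)$ we get
\[
(\partial_t+\lambda_i(u)\partial_x+b_i)(\ell_i(u)\cdot H)=b_iP^0+\cO(y,F,\delta H).
\]
This gives \eqref{st1} with $T''=b_i\mathcal T$.

\emph{Step 2.} Let $\phi\in C_c^\infty((0,1)\times\R)$ have integral one, and set $P=\phi\star P^0$, the convolution being in $(t,x)$. We have
\begin{equation}\label{st2}
P^0_t=K*(\mathbf m\cdot F)-K'*(\mathbf m\cdot XH).
\end{equation}
By \eqref{st1} and \eqref{st2}, $\nabla P^0=\cO(y,F,\delta H)$. Moreover $P^0-P=\cO(\nabla P^0)$. So $P^0$ may be replaced by $P$ in the second identity of \eqref{st1}. Since $y=NH+e+\cO(\delta H)$, we obtain
\[
H=(T''P)\,\mathbf e_i+\cO(NH,\delta H)+\cO(e,F).
\]
For $\|N\|$ and $\delta$ small, a Neumann series gives
\[
H=U(N)P+\psi,\qquad U(N)=\sum U_kN^k,\qquad U_01=\mathbf e_i+O(\delta),
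\]
with $U_k$ tame of norm at most $C^{k+1}$. From now on $\psi$ denotes any function with $\|\psi\|_\Omega\lesssim\|F\|_\Omega+\|e\|_\Omega$.

We insert this in the first identity of \eqref{st1}, and use \eqref{st2} again:
\[
P_x=\mathcal A(N)P+\phi\star\psi,\qquad P_t+(\lambda+N)P_x=\phi\star\psi .
\]
Here $\mathcal A$ is a series of the same kind as $U$, with $\mathcal A_0=O(\delta)$ and $\mathcal A_11=-\mu^{-1}+O(\delta)$. In particular $\nabla P=\mathcal B(N)P+\phi\star\psi$, for a series $\mathcal B$ with $\mathcal B_0=O(\delta)$.

\emph{Step 3.} It remains to make these relations local. Fix $z_0$. Then $P=P(z_0)+\mathcal J\nabla P$, where
\[
\mathcal Jw(z)=\int_0^1(z-z_0)\cdot w(z_0+\theta(z-z_0))\,d\theta
\]
has norm at most $1/a$ on $\mathcal Z(z_0)$. Hence
\[
P=(I-\mathcal J\mathcal B(N))^{-1}\bigl(P(z_0)+\mathcal J(\phi\star\psi)\bigr).
\]
Define the power series
\[
\Lambda(z_0,s)=\bigl[\mathcal A(s)(I-\mathcal J\mathcal B(s))^{-1}1\bigr](z_0),\qquad
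\mathsf r(z_0,s)=\bigl[U(s)(I-\mathcal J\mathcal B(s))^{-1}1\bigr](z_0).
\]
Their coefficients satisfy the stated bounds. At the point $z_0$, both $\mathcal A(N)P-\Lambda(N)P$ and $U(N)P-\mathsf r(N)P$ are bounded by
\[
C\|\phi\star\psi\|_{\mathcal Z(z_0)}\lesssim\int_\Omega e^{-a|z-z_0|}|\psi(z)|\,dz .
\]
Integration in $z_0$ completes the proof.
\end{proof}

\section{Stability of the linearized flow}\label{s4}

Fix $\rho>0$, small compared with $\rho_0$ and with the gaps between the $\lambda_i$. We first show that the norm of a solution of the scalar equations decreases. This is needed in one and in two space variables.

\begin{lemma}\label{lemL}
Let $l\in\{1,2\}$ and $\|N_\alpha\|\le2\rho$ for $1\le\alpha\le l$. Let $W(t,x_1,\dots,x_l)$ be smooth, Hilbert--valued and integrable with its derivatives, with $W(0)=0$ and
\[
W_t+\sum_\alpha(\lambda+N_\alpha)\partial_\alpha W=\Psi_0,\qquad\partial_\alpha W=\Lambda(t,x_\alpha,N_\alpha)W+\Psi_\alpha .
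\]
Where $W\neq0$, set $\omega=W/|W|$ and
\[
\sigma_\alpha=\langle N_\alpha\omega,\omega\rangle,\qquad d_\alpha=|N_\alpha\omega-\sigma_\alpha\omega|,\qquad m_\alpha=(|\sigma_\alpha|-\rho/2)_+ .
\]
Then, with $\Psi=(\Psi_0,\dots,\Psi_l)$ and $\mathcal D=\sum_\alpha(d_\alpha^2+m_\alpha^2)$,
\begin{gather}
|W|_t+\sum_\alpha\partial_\alpha\bigl((\lambda+\sigma_\alpha)|W|\bigr)+\frac1{2\mu}\sum_\alpha d_\alpha^2|W|\le C|\Psi|,\label{len}\\
\sup_t\int|W|\,dx+\iint\mathcal D\,|W|\,dx\,dt\lesssim\iint|\Psi|\,dx\,dt .\label{len2}
\end{gather}
\end{lemma}

\begin{proof}
All the functions differentiated below are Lipschitz functions of $W$. Their derivatives vanish almost everywhere on $\{W=0\}$, so we may compute where $W\ne0$.

Let $\Pi$ be the projection onto $\omega^\perp$, and omit the index $\alpha$. From $N^k-\sigma^k=\sum_jN^j\sigma^{k-1-j}(N-\sigma)$ we get $|\Pi N^k\omega|\le k(2\rho)^{k-1}d$. Hence, with $C$ independent of $\rho$,
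\begin{equation}\label{key}
|\Pi\Lambda(N)\omega+\mu^{-1}\Pi N\omega|\le C(\delta+\rho)d,\qquad
|\langle\Lambda(N)\omega,\omega\rangle+\mu^{-1}\sigma|\le C(\delta+\rho^2).
\end{equation}
Since $\partial(\sigma|W|)=\langle N\partial W,\omega\rangle+\langle\Pi N\omega,\partial W\rangle$, we have
\[
|W|_t+\sum_\alpha\partial_\alpha\bigl((\lambda+\sigma_\alpha)|W|\bigr)=\langle\omega,\Psi_0\rangle+\sum_\alpha\langle\Pi N_\alpha\omega,\partial_\alpha W\rangle .
\]
The first bound in \eqref{key} now gives \eqref{len}.

For \eqref{len2} it remains to control $m$. We have $|\partial\sigma|\,|W|\lesssim|\Pi\partial W|\lesssim d|W|+|\Psi|$. By the second bound in \eqref{key},
\[
\partial\bigl(\mathrm{sgn}(\sigma)\,m^2|W|\bigr)\le-\frac\rho{4\mu}m^2|W|+Cmd\,|W|+C|\Psi| .
\]
Integrating in space and using Young's inequality, $\int m^2|W|\lesssim\int d^2|W|+\int|\Psi|$.
\end{proof}

We now attach to an arbitrary $h$ a function to which Proposition \ref{propR} applies. Put
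\[
\mathcal N(h)=\|h(0)\|_1+\int_0^T\|\cL h\|_1\,dt .
\]
Let $E=\ell^2(\{0,1,\dots\})$ and $(Na)_k=\rho\,a_{k+1}$. For $H=(H^1,\dots,H^n)\in(\R^n\otimes E)^n$ set
\[
(\bS H)^i=(\lambda_i+N)H^i,\qquad\pi H=\sum_i(H^i)_0\in\R^n,
\]
where $(\cdot)_0$ is the zeroth coordinate in $E$. The operator $\lambda_j-\lambda_i-N$ is invertible for $j\ne i$. For $j=i$ it is onto, and its kernel is the zeroth coordinate axis. Hence the map $(A_0-\bS,\pi)$ is an isomorphism, and there are constant bounded operators $Y$, $J$ with
\[
(A_0-\bS)Y=I,\qquad\pi Y=0,\qquad\pi J=I .
\]
Let $\chi(t)=\min\{t_+,1\}$, and fix $\gamma>0$ small in terms of $\|Y\|$. The \emph{lift} of $h$ is the solution of the linear problem
\begin{equation}\label{lift}
\cL H+\gamma YK*e=J\cL(\chi h),\qquad e:=(X-\bS)H,\qquad H=0\ \text{ for }t\le0 .
\end{equation}
Applying $\pi$, we see that $\pi H=\chi h$. Set $\tn H=\|\cL H\|_\Omega+\|e\|_\Omega$. By Proposition \ref{propR} and Lemma \ref{lemL},
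\begin{equation}\label{rep}
H^j=\hat H^j+\psi^j,\quad\hat H^j=\mathsf r^j(N)Q^j,\quad
\|\psi^j\|_\Omega+\sup_t\bigl(\|Q^j\|_1+\|Q^j\|_\infty\bigr)\lesssim\tn H,
\end{equation}
where $Q^j$ solves the first two equations in \eqref{scalar} for the family $j$.

The function $v=u_x$ satisfies $\cL v=\varphi_x$, so that $\mathcal N(v)\le\delta$. We denote its lift by $V$, and the corresponding objects in \eqref{rep} by $\hat V^i=\mathsf r^i(N)P^i$.

\begin{lemma}\label{lemI}
For every $j$,
\[
\|v\otimes XH^j-H^j\otimes Xv\|_\Omega\lesssim(\delta+\tn V)\,\tn H .
\]
\end{lemma}

\begin{proof}
We may replace $H^j$ and $XH^j$ by $\hat H^j$ and $(\lambda_j+N)\hat H^j$, because $|v|+|Xv|\lesssim\delta$. Next, $v$ and $Xv$ differ from $\sum_i(\hat V^i)_0$ and $\sum_i((\lambda_i+N)\hat V^i)_0$ by terms of $L^1$ norm $\lesssim\delta+\tn V$ on $[0,T]\times\R$; here \eqref{short} takes care of $1-\chi$. Since $|\hat H^j|\lesssim\tn H$, it suffices to bound by $C\tn V\tn H$ the norm of
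\[
I_{ij}=(\hat V^i)_0\otimes(\lambda_j+N)\hat H^j-\hat H^j\otimes\bigl((\lambda_i+N)\hat V^i\bigr)_0 .
\]

\emph{Different families.} Let, say, $\lambda_i>\lambda_j$. By \eqref{len}, $|P^i|$ and $|Q^j|$ are subsolutions of continuity equations whose speeds differ by at least $c>0$. With $\Psi^P$, $\Psi^Q$ their error terms,
\begin{multline*}
\frac d{dt}\iint_{x<y}|P^i(x)||Q^j(y)|\,dx\,dy+c\int|P^i||Q^j|\,dx\\
\lesssim\|\Psi^P\|_1\|Q^j\|_1+\|P^i\|_1\|\Psi^Q\|_1 .
\end{multline*}
As $|I_{ij}|\lesssim|P^i||Q^j|$, integration in time gives the bound.

\emph{The same family.} Set $p_k=(2\rho)^{-k}(N^kP^i)_0$ and $q_k=(2\rho)^{-k}N^kQ^i$. Since $\|N\|=\rho$, the maps $P^i\mapsto(p_k)$ and $Q^i\mapsto(q_k)$ are bounded into $\ell^2$ and $\ell^2(E)$. They turn $N$ into $2\rho$ times the shift. Consider
\[
W=(W_{kl})_{k,l\ge0},\qquad W_{kl}(t,x,y)=p_k(t,x)\,q_l(t,y)-q_k(t,x)\,p_l(t,y).
\]
The series $\Lambda$ is the same for $P^i$ and $Q^i$. Hence $W$ satisfies the hypotheses of Lemma \ref{lemL}, where $N_1$ and $N_2$ are $2\rho$ times the shifts in $k$ and in $l$. By \eqref{rep}, its error terms have $L^1$ norm $\lesssim\tn V\tn H$. Moreover
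\[
I_{ii}=\sum_{k,l}(2\rho)^{k+l}\,\mathsf r_k\otimes\mathsf r_l\,\bigl(\lambda_iW_{kl}+2\rho W_{k,l+1}\bigr)(t,x,x),
\]
so that $|I_{ii}|\lesssim|W(t,x,x)|$.

To estimate this trace, note that
\[
1-|\omega_{00}|^2\le\frac{|N_1\omega|^2+|N_2\omega|^2}{4\rho^2}=\sum_\alpha\frac{\sigma_\alpha^2+d_\alpha^2}{4\rho^2}\le\frac14+\frac{\mathcal D}{2\rho^2}.
\]
Put $\eta=(\frac12-|\omega_{00}|^2)_+$. Where $\eta>0$ we have $\mathcal D\ge\rho^2/2$. Therefore
\[
|\partial_y(\eta^2|W|)|\lesssim\mathbf 1_{\{\eta>0\}}|W_y|\lesssim\mathcal D|W|+|\Psi| .
\]
On the diagonal $W_{00}=0$, so $\eta^2|W|=|W|/4$ there. It follows that
\[
|W(t,x,x)|\lesssim\int\bigl(\mathcal D|W|+|\Psi|\bigr)\,dy,
\]
and \eqref{len2} concludes the proof.
\end{proof}

\begin{theorem}\label{thL}
In both cases {\rm(R)} and {\rm(V)}, if \eqref{back} holds with $\delta$ small, then
\[
\sup_{0\le t\le T}\|h(t)\|_1\le C_1\,\mathcal N(h).
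\]
In particular, the propagator of $\cL$ between any two times has norm at most $C_1$ on $L^1$. In case {\rm(V)}, $C_1$ depends only on $A_0$ and on a bound for the second derivatives of $f$.
\end{theorem}

\begin{proof}
Let $\cQ$ be the second derivative of $\cF$ at $u$. In case (R),
\[
\cQ(a,b)=f''(u)(a,b)-\beta K'*\bigl(g''(u)(a,b)\bigr),
\]
and in case (V) only the first term is present. Thus $\cQ$ is symmetric, and is an $L^1$--bounded linear function of $a\otimes b$. We have $[\partial_t,X]=\cQ(u_t,\cdot)$, $[\partial_x,X]=\cQ(v,\cdot)$ and $u_t=\varphi-Xv$. This gives the identity on which the method rests:
\[
[\cL,X]H=\cQ(v,XH)-\cQ(H,Xv)+\cQ(\varphi,H).
\]
By \eqref{back} and \eqref{rep}, the last term has norm $\lesssim\delta\tn H$. So Lemma \ref{lemI} yields
\[
\|[\cL,X]H\|_\Omega\lesssim(\delta+\tn V)\tn H .
\]

Applying $X-\bS$ to \eqref{lift}, we get
\[
\cL e+\gamma K*e+\gamma(X-A_0)YK*e=(X-\bS)J\cL(\chi h)+[\cL,X]H .
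\]
We claim that
\begin{equation}\label{ee}
\|e\|_\Omega\lesssim\|\cL(\chi h)\|_\Omega+\|[\cL,X]H\|_\Omega .
\end{equation}
In case (R) this is Lemma \ref{lemD}(b) with $M=BY$, the terms of size $\delta\|e\|_1$ being absorbed. In case (V) we write $K*e=e+(K'*e)_x$. The equation becomes
\[
e_t+A_0e_x-e_{xx}+\gamma e=F_0+\partial_xF_1 .
\]
Up to the right side of \eqref{ee}, the norms of $F_0$ and $F_1$ are at most $C\delta\|e\|_\Omega$ and $C(\delta+\gamma)\|e\|_\Omega$, with $C$ independent of $\gamma$. The heat kernel gives $\|e\|_\Omega\le C\gamma^{-1}\|F_0\|_\Omega+C\gamma^{-1/2}\|F_1\|_\Omega$. This implies \eqref{ee} for $\gamma$ small and $\delta\ll\gamma$.

By \eqref{short}, $\|\cL(\chi h)\|_\Omega\lesssim\mathcal N(h)$. Hence \eqref{lift} and \eqref{ee} give
\[
\tn H\lesssim\mathcal N(h)+(\delta+\tn V)\tn H .
\]
Take first $h=v$. As $\tn V$ is continuous in $T$ and vanishes at $T=0$, we find $\tn V\lesssim\delta$. Then $\tn H\lesssim\mathcal N(h)$ for every $h$. Finally $\int_{t-1}^t\|\chi h\|_1\lesssim\tn H$ by \eqref{rep}, and \eqref{short} completes the proof.
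\end{proof}

\section{Existence of discontinuous solutions}\label{s5}

From now on $\cF$ and $X$ refer to case (R). For $0<\nu\le1$ we approximate \eqref{eq} by
\begin{equation}\label{visc}
u_t+f(u)_x-\nu u_{xx}=\mathcal G(u),\qquad u(0)=\bar u .
\end{equation}
The data are smooth, with $\bar u'\in W^{k,1}$ for all $k$. Put
\[
\bv{u}_\nu=\bv u+\nu\|u_x\|_\infty+\nu^2\|u_{xx}\|_\infty .
\]
Mollifying a BV function $u$ at scale $\nu$ gives such a datum, of norm $\lesssim\bv u$. As long as $\bv{u(t)}$ is small, the solution stays smooth. The heat kernel estimates in the variables $(t/\nu,x/\nu)$ then give $\sup_t\bv{u(t)}_\nu\lesssim\bv{\bar u}_\nu+\sup_t\bv{u(t)}$.

The gradient of $u$ may be as large as $\delta/\nu$. The next lemma shows that Section \ref{s2} applies all the same.

\begin{lemma}\label{lemV}
If $u$ solves \eqref{visc} and $\bv{u(t)}_\nu\lesssim\delta$ on $[0,T]$, with $\delta$ small, then $A(u)$ satisfies \eqref{damp} for $p=1$, with constants independent of $\nu$ and $T$.
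\end{lemma}

\begin{proof}
Let $\cU(t,\tau)$ be the propagator of $w_t+(A(u)w)_x=\nu w_{xx}$, and let $\cU_D$ be that of the equation in \eqref{damp}. We work on an interval of length $T_1$. In the variables $(t/\nu,x/\nu)$, the function $u$ satisfies \eqref{back} in case (V), with $\varphi=\nu\mathcal G(u)$ and with $C(1+T_1)\delta$ in place of $\delta$.

Let $\Gamma$ be a positive diagonal matrix. The change of unknown $u\mapsto k\Gamma u$ preserves $A_0$ and the viscosity. For $k$ large, the second derivatives of the new flux are bounded by $1$. Theorem \ref{thL} therefore gives
\[
\|\Gamma\,\cU(t,\tau)\,\Gamma^{-1}\|\le C_1\qquad\text{for }t-\tau\le T_1,\quad\delta\le\delta(\Gamma,T_1),
\]
where $C_1$ is independent of $\Gamma$ and $T_1$. Take $\Gamma=I$, and then the $n$ matrices obtained from $I$ by making one entry large. We find $\|\cU\|\le C_1$, and the off--diagonal entries of $\cU$ have arbitrarily small norm. Thus $\|[D,\cU]\|\le\theta$ for any given $\theta>0$, if $\delta$ is small.

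We have
\[
\cU_D(t,\tau)=\cU(t,\tau)-\int_\tau^t\cU(t,t')D\,\cU_D(t',\tau)\,dt' .
\]
The operator $\cU(t,\tau)e^{-D(t-\tau)}$ satisfies the same equation up to an error $C_1\theta T_1$. By Gronwall's lemma,
\[
\|\cU_D(t,\tau)\|\le C_1e^{-(t-\tau)\min b_i}+C(T_1)\theta .
\]
Choose $T_1$, and then $\theta$, so that this is at most $1/2$ for $t-\tau=T_1$, and iterate.
\end{proof}

We compare $u$ with the solution $\tilde u$ of the \emph{inviscid} problem with feedback
\begin{equation}\label{comp}
\tilde u_t+\cF(\tilde u)_x=K*z,\qquad z:=u-\tilde u,\qquad\tilde u(0)=K*\bar u .
\end{equation}

\begin{proposition}\label{propG}
If $\bv{\bar u}_\nu$ and $\nu(1+T)$ are small, then $u$ and $\tilde u$ are smooth on $[0,T]$, and
\begin{equation}\label{glob}
\|\tilde u_x(t)\|_{W^{2,1}}\lesssim\TV(\bar u),\qquad\|z(t)\|_{W^{1,1}}\lesssim(e^{-ct}+\nu)\,\TV(\bar u).
\end{equation}
Moreover, solutions of $h_t+(X_uh)_x=\nu h_{xx}$ satisfy $\|h(t)\|_1\lesssim\|h(0)\|_1$ on $[0,T]$.
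\end{proposition}

\begin{proof}
System \eqref{comp} is strictly hyperbolic with terms of order zero. Its smooth solution therefore persists while it is small in $W^{1,\infty}$. Let $\Sigma=\sup_t\|\tilde u_x\|_{W^{2,1}}$. The limit of $\tilde u$ at $-\infty$ is constant in time. By continuity, it thus suffices to prove \eqref{glob} under the assumption
\[
\Sigma+\sup_t\bigl(\|\tilde u\|_\infty+\|z\|_{W^{1,1}}\bigr)+\int_0^T\|z\|_{W^{1,1}}\,dt\le\delta,
\]
where $\bv{\bar u}_\nu\ll\delta$. Lemma \ref{lemV} then applies to $u$.

\emph{Estimate of $z$.} We have
\[
z_t+(f(u)-f(\tilde u))_x-\nu z_{xx}+K*z=\mathcal G(u)-\mathcal G(\tilde u)+\nu\tilde u_{xx},
\]
and
\[
(f(u)-f(\tilde u))_x=A(u)z_x+(A(u)-A(\tilde u))\tilde u_x .
\]
The last term has $W^{1,1}$ norm $\lesssim\delta\|z\|_{W^{1,1}}$. The same is true of $\mathcal G(u)-\mathcal G(\tilde u)+B(z-K*z)$. Also $\|A(u)_xz\|_1\lesssim\delta\|z\|_\infty\lesssim\delta\|z_x\|_1$.

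Hence both $z$ and $z_x$ solve the equation of Lemma \ref{lemD}(b), with $A=A(u)$, $\gamma=1$, $M=0$ and $\|F\|_1\lesssim\delta\|z\|_{W^{1,1}}+\nu\Sigma$. Since $\|z(0)\|_{W^{1,1}}\lesssim\TV(\bar u)$, Gronwall's lemma gives
\[
\|z(t)\|_{W^{1,1}}\lesssim e^{-ct}\,\TV(\bar u)+\nu\Sigma .
\]

\emph{Estimate of $\tilde u$.} Theorem \ref{thL} applies to $\tilde u$ in case (R), with $\varphi=K*z$. It gives
\[
\|\tilde u_x\|_1\lesssim\TV(\bar u)+\nu T\Sigma .
\]
For $k=2,3$, the function $\partial_x^k\tilde u$ solves \eqref{lin} with $A=A(\tilde u)$, no viscosity, and $\|F\|_1\lesssim\delta\Sigma+\|z\|_{W^{1,1}}$. Moreover $\|K*\partial_x^k\tilde u\|_1\lesssim\|\tilde u_x\|_1$. By Lemma \ref{lemD}(a),
\[
\Sigma\lesssim\TV(\bar u)+\bigl(\delta+\nu(1+T)\bigr)\Sigma .
\]
This proves \eqref{glob}.

\emph{Estimate of $h$.} Fix $t_1\le T$ and a test function $\zeta$ with $|\zeta|\le1$. Solve backwards
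\[
\psi_t+X_{\tilde u}^*\psi_x=0,\qquad\psi(t_1)=K*\zeta .
\]
By Theorem \ref{thL} and duality, $\|\psi\|_\infty\lesssim1$. After the reflection $(t,x)\mapsto(t_1-t,-x)$, the functions $\psi_x$ and $\psi_{xx}$ solve \eqref{lin} with the matrix $A(\tilde u)^T$, no viscosity, and $\|F\|_\infty\lesssim\delta\|\psi_x\|_{W^{1,\infty}}$. Lemma \ref{lemD}(a) with $p=\infty$ gives $\|\psi\|_{W^{2,\infty}}\lesssim1$. Now
\[
\int\zeta\cdot K*h(t_1)=\int\psi(0)\cdot h(0)+\int_0^{t_1}\!\!\int\bigl(\psi_x\cdot(X_u-X_{\tilde u})h+\nu\psi_{xx}\cdot h\bigr),
\]
and $X_u-X_{\tilde u}$ has norm $\lesssim\|z\|_\infty$ on $L^1$. By \eqref{glob},
\[
\sup_t\|K*h\|_1\lesssim\|h(0)\|_1+\bigl(\TV(\bar u)+\nu T\bigr)\sup_t\|h\|_1 .
\]
On the other hand, $\sup_t\|h\|_1\lesssim\|h(0)\|_1+\sup_t\|K*h\|_1$ by Lemmas \ref{lemD}(a) and \ref{lemV}. The two inequalities give the claim.
\end{proof}

We now let $\nu\to0$. For an interval $I$ we write $I_t=I+[-\bar ct,\bar ct]$, where $\bar c$ is a large constant. Given $\bar u$ and $x_0$, we denote by $\bar u^{x_0}$ the Riemann datum with values $\bar u(x_0\pm)$ for $\pm x>0$.

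\begin{proposition}\label{propS}
On data with $\bv{\bar u}$ small there is a translation invariant semigroup $S^1_t$ of weak solutions of \eqref{eq} which satisfies \eqref{main} and Theorem \ref{th2} with $\e=1$. Moreover, for all open intervals $I$ and all $x_0$,
\begin{gather}
\int_I|S^1_t\bar u-S^1_t\bar w|\lesssim\int_{I_t}|\bar u-\bar w|+1\qquad(t\ge0),\label{loc}\\
\TV(S^1_t\bar u;I)\lesssim\TV(\bar u;I_t)+t\qquad(t\le1),\label{tame}\\
(S^1_t\bar u)(x_0+t\,\cdot)\to S_1\bar u^{x_0}\quad\text{in }L^1_{loc}\text{ as }t\to0.\label{blow}
\end{gather}
\end{proposition}

\begin{proof}
Join two data by a segment and differentiate the solution of \eqref{visc} along it. Proposition \ref{propG} shows that the flow is $L^1$--Lipschitz, uniformly for $\nu(1+t)$ small. By \eqref{glob} and the equation, the solutions are compact in $C([0,T];L^1_{loc})$ as $\nu\to0$. Their limits solve \eqref{eq} and, for mollified data, inherit \eqref{main} and Theorem \ref{th2}.

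Let $u$, $w$ be two limits along the same sequence, with sources $\varphi=\mathcal G(u)$ and $\varphi'=\mathcal G(w)$. We also allow $w(t)=S_t\bar w$, with $\varphi'=0$. We claim that, for $t\le1$,
\begin{equation}\label{star}
\int_I|u-w|(t)\lesssim\int_{I_t}|\bar u-\bar w|+\int_0^t\!\!\int_{I_t}|\varphi-\varphi'| .
\end{equation}
For $\nu>0$, regard the sources as given functions, and interpolate data and sources linearly. By Theorem \ref{thL} in case (V) and a continuity argument, the intermediate solutions stay small on $[0,1]$, and their propagators $\cU$ are bounded on $L^1$. In $L^1$ with weight $e^{-\mathrm{dist}(x,I)/\nu}$, the heat kernel gives $\|\cU(t,\tau)\|\lesssim e^{\bar c(t-\tau)/\nu}$. We use the first bound for $h\mathbf 1_{I_t}$ and the second for the rest of $h$:
\[
\int_I|\cU(t,\tau)h|\lesssim\int e^{-\mathrm{dist}(x,I_t)/\nu}|h|\,dx .
\]
Duhamel's formula, integration along the segment and the limit $\nu\to0$ give \eqref{star}.

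Let $u$, $w$ both solve \eqref{eq}, and put $\varpi=e^{-\mathrm{dist}(x,I)/2}$. Convolution with $K$ is bounded on $L^1(\varpi\,dx)$. Summing \eqref{star} over unit intervals and using Gronwall's lemma, we get
\begin{equation}\label{wt}
\|\varpi\,(u-w)(t)\|_1\lesssim e^{Ct}\|\varpi\,(\bar u-\bar w)\|_1 .
\end{equation}
Choose a sequence $\nu\to0$ along which the solutions converge for a countable $L^1_{loc}$--dense set of data. By \eqref{wt} they then converge for all data, and the limit depends only on the limit of the data. This defines $S^1_t$ and gives the semigroup property.

To prove \eqref{loc}, introduce the datum equal to $\bar u$ on $I_t$ and to $\bar w$ elsewhere. Compare it with $\bar w$ by \eqref{main}, and with $\bar u$ by \eqref{wt}, taking $\bar c\ge2C$. Estimate \eqref{tame} follows from \eqref{star} applied to translates of $u$. Finally, \eqref{blow} follows from \eqref{star} with $w$ the Riemann solution of \eqref{red} centred at $x_0$ and $I$ an interval of length $O(t)$.
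\end{proof}

\section{Uniqueness and the singular limit}\label{s6}

We recall two standard facts \cite[Theorems 2.6 and 2.9]{Br}. Let $u$ be a weak solution of \eqref{eq} or \eqref{red} with $\bv{u(t)}$ small; it is $L^1$--Lipschitz in time. First, for almost every $\tau$ and every $x_0$ there is a speed $s$ such that
\begin{equation}\label{struct}
u(\tau+t,x_0+t\,\cdot)\to u(\tau)^{x_0}(\cdot-s)\quad\text{in }L^1_{loc}\text{ as }t\to0^+,
\end{equation}
and the Rankine--Hugoniot condition holds. Second, if a semigroup $\hat S$ satisfies \eqref{main}, then
\begin{equation}\label{err}
\|u(T)-\hat S_Tu(0)\|_1\lesssim\int_0^T\liminf_{t\to0^+}\frac1t\,\|u(\tau+t)-\hat S_tu(\tau)\|_1\,d\tau .
\end{equation}

\begin{lemma}\label{lemU}
Let $\hat S$ be a semigroup of weak solutions of \eqref{eq}, or of \eqref{red}, which satisfies \eqref{main} and \eqref{tame}. Assume that $(\hat S_t\bar u)(x_0+t\,\cdot)\to\bar u^{x_0}(\cdot-s)$ in $L^1_{loc}$ as $t\to0$, whenever $\bar u$ is continuous at $x_0$ or has there an admissible shock of speed $s$. Then every admissible solution of the same equation with $\sup_t\bv{u(t)}$ small is a trajectory of $\hat S$.
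\end{lemma}

\begin{proof}
Let $\tau$ be a time at which \eqref{struct} holds, all jumps are admissible, and $t\mapsto\TV(u(t))$ is approximately continuous. Almost every $\tau$ has these properties. Shift it to $0$, and set $w(t)=\hat S_tu(0)$.

Given $\eta>0$, choose finitely many points $x_k$ such that $u(0)$ has variation $V_k\le\eta$ on each complementary open interval $I^k$. Let $I^k(t)$ be $I^k$ shortened by $\bar ct$ at each finite end. On $|x-x_k|\le\bar ct$, the $L^1$ norm of $u(t)-w(t)$ is $o(t)$, by \eqref{struct} and the assumption.

By lower semicontinuity, $\liminf\TV(u(t);I^k(t))\ge V_k$. By \eqref{struct}, the lower limit of the variation of $u(t)$ on $|x-x_k|<\bar ct$ is at least the jump of $u(0)$ at $x_k$. These lower bounds add up to $\TV(u(0))$. Hence $\TV(u(t);I^k(t))\to V_k$ along a set of times of density one at $0$. For $w$, \eqref{tame} gives $\TV(w(t);I^k(t))\lesssim V_k+t$.

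Let $a$ be a value taken by $u(0)$ on $I^k$. Then
\begin{equation}\label{frozen}
(u-w)_t+A(a)(u-w)_x=\bigl(f(w)-A(a)w\bigr)_x-\bigl(f(u)-A(a)u\bigr)_x,
\end{equation}
up to a source of $L^1$ norm $O(t)$. The mass of the right side on $I^k(t)$ is bounded, and it is $\lesssim V_k^2+o(1)$ along the above set of times. Integrating along the characteristics of $A(a)$,
\[
\int_{I^k(t)}|u-w|(t)\lesssim tV_k^2+o(t).
\]
Since $\sum V_k^2\lesssim\eta$ and $\eta$ is arbitrary, the integrand in \eqref{err} vanishes at $\tau$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th1} and \ref{th2}]
By scaling we may take $\e=1$. The estimates are in Proposition \ref{propS}. Compare \eqref{blow} with \eqref{struct}: for almost every $\tau$, each jump of $S^1_\tau\bar u$ is preserved by $S$. It is then admissible by Theorem \ref{thBB}. By \eqref{blow} and the same theorem, $S^1$ satisfies the hypotheses of Lemma \ref{lemU}, which gives uniqueness.
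\end{proof}

Shock profiles are what identifies the singular limit. We need them for arbitrary fluxes and for the non--strict Liu condition, so we include a proof.

\begin{lemma}\label{lemP}
Let $(u_-,u_+;s)$ be an admissible shock close to $0$, and let $\eta>0$. There is a finite chain of states from $u_-$ to $u_+$, of total variation $\lesssim|u_+-u_-|$, with the following property. Each consecutive pair satisfies the Rankine--Hugoniot condition with speed $s$, and either has size at most $\eta$ or is joined by a Lipschitz travelling wave of \eqref{eq} of variation $\lesssim|u_+-u_-|$.
\end{lemma}

\begin{proof}
Let $i$ be the family of the shock, and $w_\pm=g(u_\pm)$. For $\sigma$ near $\lambda_i$, consider the equations
\[
f(u)-f(u_-)-\sigma(u-u_-)=F\beta,\qquad g(u)=w .
\]
Since $\beta_i\ne0$, the implicit function theorem solves them as $u=\Phi(w,\sigma)$ and $F=(w-w_-)E(w,\sigma)$, smoothly also in $u_-$. For $u_-=0$ we compute $E(w_-,\sigma)=\bigl(\sum_jb_j/(\lambda_j-\sigma)\bigr)^{-1}$. Hence $E_\sigma$ is close to $-1/b_i$.

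The Hugoniot curve is given by $E=0$. Liu's condition therefore says that $E(w,s)\ge0$ between $w_-$ and $w_+$. So $F(w):=(w-w_-)E(w,s)$ vanishes at $w_\pm$ and, where it is nonzero in between, has the sign of $w_+-w_-$.

For any two zeros of $F$, the states $\Phi(\cdot,s)$ satisfy the Rankine--Hugoniot condition. We can select finitely many zeros so that consecutive ones are either as close as we please or the endpoints of an interval $I$ inside which $F\ne0$. It remains to solve $K'*w=F(w)$ with $w$ monotone across such an $I$; the travelling wave is then $\Phi(w,s)$.

On $I$, the function $\alpha=FF'$ vanishes at the endpoints and has Lipschitz constant $O(|I|^2)$. Let $\mathcal C$ be the compact convex set of maps $W:I\to I$ that fix the endpoints and have slopes in $[\frac12,2]$. For $W\in\mathcal C$, the flow $\zeta_\tau$ of the vector field $-\alpha\circ W$ has slopes between $e^{-\tau/2}$ and $e^{\tau/2}$. Thus
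\[
W\mapsto\int_0^\infty e^{-\tau}\zeta_\tau\,d\tau
\]
maps $\mathcal C$ continuously into itself. By Schauder's theorem it has a fixed point, which satisfies $W(y)+\alpha(W(y))W'(y)=y$ almost everywhere.

Let $y(x)$ be a heteroclinic solution of $y'=F(W(y))$, and put $w=W(y)$. Then $y''=\alpha(w)W'(y)=y-w$. Hence $y=K*w$ and $K'*w=F(w)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
After rescaling, the last term in \eqref{loc} becomes $\e$. By \eqref{main} and a diagonal argument, every sequence $\e\to0$ has a subsequence along which $S^\e_t\bar u^\e\to\hat S_t\bar u$ whenever $\bar u^\e\to\bar u$, locally uniformly in time. Since $\|q\|_1\lesssim\e\,\TV(u)$, the limit $\hat S$ is a semigroup of weak solutions of \eqref{red}. It is translation invariant, satisfies \eqref{main}, and
\begin{equation}\label{loc0}
\int_I|\hat S_t\bar u-\hat S_t\bar w|\lesssim\int_{I_t}|\bar u-\bar w| .
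\end{equation}
In particular it satisfies \eqref{tame}.

We claim that $\hat S$ preserves every small admissible shock. A Lipschitz travelling wave $U((x-st)/\e)$ of small variation is a trajectory of $S^\e$, by uniqueness. So $\hat S$ preserves any jump having such a profile. Next, a Rankine--Hugoniot jump of size $\theta$ and its evolution under $\hat S$ are two weak solutions with the same datum and variation $O(\theta)$. By \eqref{frozen}, they differ in $L^1$ by $O(\theta^2t)$.

Given an admissible shock, place the jumps of Lemma \ref{lemP} at distinct nearby points, and let them all travel with speed $s$. By \eqref{loc0} and \eqref{err}, this weak solution stays within $C\eta t$ of the trajectory of $\hat S$ with the same datum. Letting the points merge, and then $\eta\to0$, we obtain the claim.

By the claim and \eqref{loc0}, $\hat S$ satisfies the hypotheses of Lemma \ref{lemU}. As $S_t\bar u$ is an admissible solution of \eqref{red}, we conclude that $\hat S_t\bar u=S_t\bar u$. The limit is thus independent of the subsequence, and the whole family converges.
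\end{proof}

\end{document}
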